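# The exact exponential cost of rank-one sketching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many rank-one measurements are needed for basic linear algebra on $(\mathbb C^n)^{\otimes q}$. For norm estimation, trace estimation and least squares, the answer over all adaptive algorithms is $\beta_n^q$ up to polynomial factors. The base is explicit and tends to $1/\min_{x>0}\Gamma(x)=1.129\ldots$ as $n\to\infty$. For oblivious embeddings the optimal base is strictly larger, tends to $e^{1-\gamma}=1.526\ldots$, and is attained by a Khatri–Rao sketch. We also prove unconditional exponential lower bounds for Kronecker matrix–vector queries. The lower bounds rest on a new sharp noncommutative Khintchine inequality. The optimal algorithm is a Metropolis chain.

## 1. Introduction

Let $n\ge2$ and $N=n^q$. A *product vector* is a vector $x=x_1\otimes\cdots\otimes x_q$ with $x_i\in\mathbb C^n$.

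Chen, Li, Newton and Wright [1] observed that sketches for PDE inverse problems should have product vectors as rows. Such a row, with $q=2$, costs one forward and one adjoint solve. They asked whether these sketches can perform as well as unstructured ones. The same constraint arises for large $q$ in tensor computation and quantum many-body simulation. We determine its cost for general inputs as a function of $q$.

### Previous results

**Upper bounds.** After [1–4], Beretta and Musco [5] showed that $2^{O(q)}k\varepsilon^{-2}\log^{q+1}(k/\varepsilon\delta)$ random product rows embed a $k$-dimensional subspace with distortion $\varepsilon$ and failure probability $\delta$. For fixed $q$, this is optimal up to logarithms. Meyer and Avron [6] estimate the trace of a positive semidefinite (PSD) matrix with $O((2n/(n+1))^q\varepsilon^{-2})$ product queries. They suggested that other algorithms might avoid the exponential cost.

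**Lower bounds.** Exponential lower bounds were known for particular estimators [6]. Meyer, Swartworth and Woodruff [7] proved them, with unspecified bases, for adaptive algorithms *whose queries form a well-conditioned matrix*. They also treated queries with entries in a small alphabet. They left open whether subexponentially many unrestricted rank-one measurements can estimate a norm.

### New results

Let $u=u_1\otimes\cdots\otimes u_q$, where the $u_i$ are independent and uniform on the sphere of radius $\sqrt n$ in $\mathbb C^n$. Thus $\mathbb E\,uu^*=I$. Let $X$ be the squared modulus of one coordinate of $u_1$. For $\alpha>-1$,
$$
\kappa(\alpha):=\mathbb EX^\alpha=n^\alpha\prod_{j=1}^{n-1}\frac{j}{j+\alpha}.
$$
Define
$$
\beta=\beta_n=\frac1{\min_{0\le\alpha\le1}\kappa(\alpha)},\qquad \theta=\theta_n=e^{\kappa'(1)}.
$$

| Base of the exponential | $n=2$ | $n\to\infty$ |
|---|---|---|
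| Upper bound of [6] | $4/3$ | $2$ |
| Optimal oblivious embedding, $\theta_n$ | $2/\sqrt e=1.213\ldots$ | $e^{1-\gamma}=1.526\ldots$ |
| Optimal adaptive algorithm, $\beta_n$ | $2/(e\log2)=1.061\ldots$ | $1/\min\Gamma=1.129\ldots$ |

Algorithms may be randomized and adaptive. They query arbitrary product vectors $x$, receive exact answers, and have unlimited computing power. A *factor-$D$ estimate* of $v$, where $D\ge1$, is a number in $[v,Dv]$. The letters $c,C$ denote positive absolute constants.

**Theorem 1 (adaptive complexity).** Consider three problems.

1. Estimate $\|w\|^2$, for $w\in\mathbb C^N$, from values $x^*w$.
2. Estimate $\operatorname{tr}A$, for PSD $A$, from values $x^*Ax$.
3. Find $y$ approximately minimizing $\|Ay-b\|^2$ from sketched rows $x^*[A\ b]$, where $[A\ b]$ has $k$ columns.

Put $k=1$ in the first two problems. Each can be solved within a factor $1+\varepsilon$, for $0<\varepsilon\le1/2$ and with probability $0.9$, using
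$$(kq/\varepsilon)^C\,\beta^q$$
queries. Any algorithm achieving factor $D$ with probability $2/3$ needs
$$c\,\beta^q/D$$
queries. The lower bound holds for real inputs and, in problem 3, for a single unknown.

**Theorem 2 (matrix–vector queries).** Suppose a query returns the whole vector $Ax$, where $A$ is real and PSD. For a factor-$D$ estimate with probability $2/3$:

1. the largest eigenvalue requires $c\beta^q/D^2$ queries;
2. the trace requires $c(9/8)^{q/4}/(q\sqrt D)$ queries.

Part 1 removes the conditioning hypothesis from the eigenvalue bound of [7]. The conditional trace bound of [7] concerns only the weaker oracle $x^*Ax$.

**Theorem 3 (oblivious embeddings).**

1. Let $S=\sum_{j=1}^tc_jx_j^*$ be any random matrix in which the $x_j$ are product vectors and the $c_j$ are arbitrary vectors. Suppose each fixed real $w$ satisfies $\frac12\|w\|^2\le\|Sw\|^2\le2\|w\|^2$ with probability at least $2/3$. Then $t\ge\theta^qe^{-C\sqrt q}$.
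2. Let the rows of $S$ be $t$ independent copies of $u^*/\sqrt t$. For $\varepsilon,\delta\in(0,1)$, put $t_0=Ck\varepsilon^{-2}\log(2k/\delta)$. If
$$t\ge t_0\,\theta^q\exp\big(2\sqrt{q\log(2t_0/\delta)}\big),$$
then with probability $1-\delta$, $S$ preserves all squared norms in a given $k$-dimensional subspace within $1\pm\varepsilon$.

All the lower bounds come from the following inequality. Write $\|M\|_p^p=\operatorname{tr}(MM^*)^{p/2}$.

**Theorem 4 (sharp Khintchine inequality).** Let $M_1,\dots,M_n$ be complex matrices of the same size, and let $g_i$ be independent standard complex Gaussians. For $0<\alpha\le1$,
$$
\mathbb E\Big\|\sum_ig_iM_i\Big\|_{2\alpha}^{2\alpha}\le\frac{\Gamma(1+\alpha)}2\Big[\operatorname{tr}\Big(\sum_iM_iM_i^*\Big)^\alpha+\operatorname{tr}\Big(\sum_iM_i^*M_i\Big)^\alpha\Big].
$$
Equality holds for scalars.

Jensen's inequality gives this with $1$ in place of $\Gamma(1+\alpha)$. We apply the theorem once per tensor factor, so the improved constant becomes the base of the exponential.

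**Real queries.** The map $z\mapsto\bigotimes_i(a_i+zb_i)$ is a polynomial of degree at most $q$. By interpolation, every complex product vector is a linear combination of $q+1$ real ones. Hence, for oracles linear in the query, restricting to real queries costs only a factor $q+1$.

## 2. Elementary facts

For a standard complex Gaussian $g\in\mathbb C^n$, the variable $|g_1|^2$ is distributed as $X$ times the independent mean-one variable $\|g\|^2/n$. Thus $\mathbb E\varphi(X)\le\mathbb E\varphi(|g_1|^2)$ for convex $\varphi$. In particular,
$$
\kappa(\alpha)\ge\Gamma(1+\alpha)\ge\max(\tfrac12,e^{-\alpha})\quad(0\le\alpha\le1),\qquad\kappa(-\tfrac12)<2,\qquad\mathbb Ee^{X/2}\le2.\tag{1}
$$
We have $\kappa(0)=\kappa(1)=1$ and $0<(\log\kappa)''<2$ on $[0,\infty)$. Therefore $1<\beta\le2$ and
$$
\kappa(1+r)\le\theta^re^{r^2}\qquad(r\ge-1).\tag{2}
$$

If $Y=u^*Bu$ with $B\succeq0$ and $\operatorname{tr}B=1$, then
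$$
\mathbb EY^p\le\kappa(p)^q\qquad(p\ge1\text{ or }-1<p<0).\tag{3}
$$
To see this, let $Y_i=\mathbb E[Y\mid u_1,\dots,u_i]$. Given the earlier factors, $Y_i/Y_{i-1}$ is a PSD form of trace one in $u_i$. It is therefore a convex combination of variables distributed as $X$. Now apply Jensen's inequality for each $i$.

## 3. The Khintchine inequality

The case $\alpha=1$ is an identity, so let $0<\alpha<1$. Write $M(z)=\sum z_iM_i$. For Hermitian $n\times n$ matrices $Z$, define
$$
A(Z)=\sum_{i,j}Z_{ij}M_iM_j^*,\qquad B(Z)=\sum_{i,j}Z_{ij}M_j^*M_i.
$$
Then $A(zz^*)=M(z)M(z)^*$ and $B(zz^*)=M(z)^*M(z)$. For $Z\succeq0$, put
$$h(Z)=\operatorname{tr}A(Z)^\alpha+\operatorname{tr}B(Z)^\alpha.$$
After removing the common kernels of the $M_i$ and of the $M_i^*$, we may assume that $A(I)$ and $B(I)$ are invertible. Then $h$ is continuous on the PSD cone and smooth in its interior.

Theorem 4 compares $h(I)$ with the values of $h$ at rank-one matrices. We obtain this comparison from a minimum principle. Let $(E_a)$ be an orthonormal basis of the Hermitian matrices, and define the elliptic operator
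$$
\mathcal Lh(Z)=\sum_a\frac{d^2}{ds^2}\Big|_{s=0}h\big(Z+sZ^{1/2}E_aZ^{1/2}\big),\qquad Z\succ0.
$$
It is independent of the basis and commutes with unitary conjugation.

**Lemma 5.** $\mathcal Lh\le\alpha(\alpha-1)h$.

*Proof.* Replacing $M(z)$ by $M(Z^{1/2}z)$ reduces the claim to $Z=I$. Write $A=A(I)$ and $B=B(I)$. We have
$$x^\alpha=c_\alpha\int_0^\infty\log(1+x/r)\,r^{\alpha-1}dr,\qquad c_\alpha>0.$$
Also, $\alpha(\alpha-1)h(I)$ is the second derivative of $s\mapsto h((1+s)I)$ at zero. It therefore suffices to prove
$$
\mathcal Lh_r(I)\le\frac{d^2}{ds^2}\Big|_{s=0}h_r((1+s)I)\tag{4}
$$
for $h_r(Z)=\log\det(I+A(Z)/r)+\log\det(I+B(Z)/r)$.

Put $R=(r+A)^{-1}$ and $R'=(r+B)^{-1}$. The second derivative of $h_r$ in direction $E$ is
$$-\operatorname{tr}[(RA(E))^2]-\operatorname{tr}[(R'B(E))^2].$$
Since $\sum_a(E_a)_{ij}(E_a)_{kl}=\delta_{il}\delta_{jk}$, inequality (4) is equivalent to
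$$
\Big\|\sum_iM_i^*RM_i\Big\|_F^2+\Big\|\sum_iM_iR'M_i^*\Big\|_F^2\ge\|RA\|_F^2+\|R'B\|_F^2.\tag{5}
$$

Choose bases in which $A=\operatorname{diag}(a_j)$ and $B=\operatorname{diag}(b_k)$. The weights $w_{jk}=\sum_i|(M_i)_{jk}|^2$ have row sums $a_j$ and column sums $b_k$. Apply $\|P\|_F^2\ge2\operatorname{tr}PQ-\|Q\|_F^2$ to the two terms on the left of (5), with $Q=R'B$ and $Q=RA$ respectively. The left side minus the right side is then at least
$$
2\sum_{j,k}w_{jk}\Big[\frac{a_j+b_k}{(r+a_j)(r+b_k)}-\frac{a_j}{(r+a_j)^2}-\frac{b_k}{(r+b_k)^2}\Big].
$$
The bracket equals $r\big(\frac1{r+a_j}-\frac1{r+b_k}\big)^2\ge0$. ∎

*Proof of Theorem 4.* With $U$ Haar distributed on the unitary group, let
$$
H(Z)=\mathbb E\,h(UZU^*),\qquad J(Z)=\frac{\mathbb E(g^*Zg)^\alpha}{\Gamma(1+\alpha)}.
$$
Lemma 5 gives $\mathcal LH\le\alpha(\alpha-1)H$. Since $\sum_a(y^*E_ay)^2=\|y\|^4$, we have $\mathcal LJ=\alpha(\alpha-1)J$. We prove by induction on $n$, for all tuples $(M_i)$, that
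$$
H(Z)\ge H(e_1e_1^*)\,J(Z)\qquad(Z\succeq0).\tag{6}
$$
For $n=1$ this is homogeneity.

Suppose first that $Z$ is singular. By unitary invariance we may take $Z=Z'\oplus0$. For fixed $U$, the function $Z'\mapsto h(U(Z'\oplus0)U^*)$ is the function $h$ associated with the matrices $M(Ue_1),\dots,M(Ue_{n-1})$. Apply the induction hypothesis to this tuple and average over $U$. This gives (6).

In general, the ratio $\rho=H/J$ is continuous and homogeneous of degree zero. It therefore attains its minimum over nonzero PSD matrices. Write $\mathcal L=\sum a^{lm}(Z)\partial_l\partial_m$ in real coordinates. In the open cone,
$$
J\,\mathcal L\rho+2\sum a^{lm}\,\partial_lJ\,\partial_m\rho=\mathcal LH-\rho\,\mathcal LJ\le0.
$$
The coefficients are smooth, $(a^{lm})$ is positive definite, and there is no zeroth-order term. Hopf's strong minimum principle [8, Theorem 3.5] says that such a function is constant if it attains an interior minimum. So in every case the minimum is attained at a singular matrix, where (6) is already known.

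Finally take $Z=I$ in (6). Polar coordinates give
$$H(e_1e_1^*)J(I)=\frac{2\,\mathbb E\|M(g)\|_{2\alpha}^{2\alpha}}{\Gamma(1+\alpha)},$$
and $H(I)=h(I)$. ∎

**Remark (all real exponents $p\ge4$).** Buchholz [9] found the optimal constant in the noncommutative Khintchine inequality for even integers $p=2\alpha$. Our proof gives Theorem 4 for every real $\alpha\ge2$ as well. Only Lemma 5 needs rechecking.

- For $2<\alpha<3$, use the integrand $\log(1+x/r)-x/r+x^2/2r^2$. Its polynomial terms give equality in (4). The case $\alpha=2$ follows by continuity.
- For $\alpha\ge3$, convexity of $x^{\alpha-2}$ bounds the second derivative of $\operatorname{tr}(A+sY)^\alpha$ at zero by $\alpha(\alpha-1)\operatorname{tr}A^{\alpha-2}Y^2$. After summation with the weights $w_{jk}$, the lemma reduces to $a^{\alpha-2}b+b^{\alpha-2}a\le a^{\alpha-1}+b^{\alpha-1}$.

In this range $h$ is convex, so we may discard the imaginary directions $E_a$ and average over the orthogonal group. This proves the version for real Gaussians, with the optimal constant $\mathbb E|g_1|^p$ in place of $\Gamma(1+\alpha)$. The remark is not used below.

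### Spans of product vectors

**Proposition 6.** Let $S=\sum_{j=1}^tc_jx_j^*$ with product vectors $x_j$. For $0<\alpha\le1$,
$$
\mathbb E\|Su\|^{2\alpha}\le\kappa(\alpha)^q\,t^{1-\alpha}\|S\|_F^{2\alpha}.
$$
In particular, if $V$ is spanned by at most $t$ product vectors, its orthogonal projection $P_V$ satisfies
$$
\mathbb E\|P_Vu\|^{2\alpha}\le t\,\kappa(\alpha)^q.\tag{7}
$$

*Proof.* In polar coordinates, Theorem 4 reads
$$
\mathbb E\|M(u_i)\|_{2\alpha}^{2\alpha}\le\frac{\kappa(\alpha)}2\big(\|M_{\rm row}\|_{2\alpha}^{2\alpha}+\|M_{\rm col}\|_{2\alpha}^{2\alpha}\big),
$$
where $M_{\rm row}$ and $M_{\rm col}$ are the block row and block column formed from $M_1,\dots,M_n$.

Apply this to the one-column matrix $Su$ as a function of $u_q$. The two resulting matrices are linear in $u_{q-1}$, so we can repeat the step. After $q$ steps,
$$
\mathbb E\|Su\|^{2\alpha}\le\kappa(\alpha)^q\,2^{-q}\sum_{I\subseteq[q]}\|S_I\|_{2\alpha}^{2\alpha},
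$$
where, up to the ordering of rows and columns,
$$S_I=\sum_{j=1}^t\Big(c_j\otimes\bigotimes_{i\in I}\bar x_{ji}\Big)\Big(\bigotimes_{i\notin I}\bar x_{ji}\Big)^T.$$
Each $S_I$ has rank at most $t$ and the same Frobenius norm as $S$. Hölder's inequality gives the first claim. The matrix $P_V$ has the required form and $\|P_V\|_F^2\le t$, which gives (7). ∎

No condition number appears in (7). Choosing the minimizing $\alpha$ and applying Markov's inequality gives
$$
\mathbb P(\|P_Vu\|>\tau)\le t\,\beta^{-q}\tau^{-2}\qquad(0<\tau\le1).\tag{8}
$$

## 4. Lower bounds for adaptive algorithms

As in [7], we plant a product signal in Gaussian noise.

**Lemma 7.** Suppose an algorithm adaptively chooses subspaces $W_1\subseteq\dots\subseteq W_t$ of a real Euclidean space and observes the projections of its input onto them. Let $G$ be a standard Gaussian vector and $\sigma$ an independent random vector. Suppose that, when the input is $G$,
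$$\mathbb P(\|P_{W_t}\sigma\|>1/20)\le1/20.$$
Then the output distributions on $G$ and $G+\sigma$ are within total variation distance $3/40$.

*Proof.* Fix $\sigma$ and the algorithm's random seed. Stop the algorithm just before the first observation for which $\|P_{W_j}\sigma\|>1/20$.

Given the past, the new information at step $j$ is a Gaussian vector with identity covariance on $W_j\ominus W_{j-1}$. Its mean is zero for one input and the projection of $\sigma$ for the other. By the chain rule, the stopped transcripts have relative entropy at most $\frac12(1/20)^2$. By Pinsker's inequality, they are within total variation distance $1/40$.

For any set $O$ of outputs, it follows that
$$\mathbb P_{G+\sigma}(O)\ge\mathbb P_G(O)-\mathbb P_G(\text{stopped})-1/40.$$
Average over $\sigma$ and the seed. ∎

Let $s$ be the longer of $\operatorname{Re}u$ and $\operatorname{Im}u$, so that $N/2\le\|s\|^2\le N$. For an algorithm making $t$ queries, let $V$ be the span of the queries and their complex conjugates. It is spanned by $2t$ product vectors. Since $P_V$ is real, $\|P_Vs\|\le\|P_Vu\|$. On pure noise, $V$ is independent of $u$. So (8) shows that, for $\lambda\ge1$,
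$$
t\le c\beta^q/\lambda^2\quad\Longrightarrow\quad\mathbb P\big(\sqrt2\lambda\|P_Vs\|>1/20\big)\le1/20.\tag{9}
$$

### The lower bounds in Theorem 1

Take $\lambda=C\sqrt D$ and suppose $t\le c\beta^q/\lambda^2$.

**Norms and quadratic forms.** With probability at least $0.99$, $\|G\|^2\le100N$. On this event $\|G+\lambda s\|^2>100DN$. A factor-$D$ estimator would therefore have output distributions on the two inputs at distance at least $1/3-0.02$. Its observations are determined by the projection of the input onto $V\cap\mathbb R^N$, so this contradicts Lemma 7 and (9). Taking $A=ww^T$ gives the bound for problem 2.

**Least squares.** For a sign $\zeta$, use the two columns
$$a=G_1+\lambda s,\qquad b=G_2+\zeta\lambda s.$$
With probability at least $0.98$, both noise vectors have norm at most $10\sqrt N$. Then $y=\zeta$ has residual at most $20\sqrt N$. If $\zeta\operatorname{Re}y\le0$, then $|y-\zeta|\ge(1+|y|)/\sqrt2$, and so
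$$
\|ay-b\|\ge(1+|y|)(\lambda/2-10)\sqrt N>20\sqrt{DN}.
$$
A successful output therefore reveals $\zeta$. The two output distributions must be at distance at least $1/3-0.04$. But by Lemma 7 and (9), each is within $3/40$ of the output distribution on pure noise. ∎

### Proof of Theorem 2

Let $G$ be a standard Gaussian in the space of real symmetric $d\times d$ matrices with the Frobenius inner product. For an absolute constant $C_0\ge1$, we have $\|G\|\le C_0\sqrt d$ with probability at least $0.99$.

Knowing a symmetric matrix $B$ on a subspace $Y$ amounts to knowing its orthogonal projection
$$\Pi_YB=B-(I-P_Y)B(I-P_Y).$$
We have
$$
\|\Pi_Y(vv^T)\|_F\le\sqrt2\,\|v\|\,\|P_Yv\|.\tag{10}
$$
We cut the algorithm off after $t$ queries on every input, including the rare inputs below that are not PSD.

**Largest eigenvalue.** Compare
$$A_0=C_0\sqrt N\,I+G\quad\text{and}\quad A_1=A_0+\lambda ss^T/\|s\|,\qquad\lambda=3C_0D.$$
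With probability at least $0.99$, both are PSD, $\|A_0\|\le2C_0\sqrt N$, and $\|A_1\|>2C_0D\sqrt N$. Lemma 7, (9) and (10) give $t\ge c\beta^q/D^2$.

**Trace.** The preceding spike hardly changes the trace. We instead hide one heavy direction among many decoys.

Padding with zeros reduces the problem to $n=2$, where $\kappa(1/2)=\sqrt{8/9}$. Suppose $1\le t\le c(9/8)^{q/4}/(q\sqrt D)$. In particular, $2t\le N$. Set
$$m=\lceil C_1tq^2\rceil,\qquad\tau=\frac1{1600C_0Dm}.$$

We claim that there are fixed realizations $u^{(1)},\dots,u^{(m)}$ of $u$ and vectors $g_1,\dots,g_m\in\mathbb R^N$ with $\sum\|g_j\|^2\le2mN$, such that for *every* space $V$ spanned by at most $2t$ product vectors:

- **(a)** at most $m/20$ indices $j$ satisfy $\|P_Vu^{(j)}\|>\tau$;
- **(b)** every real $w\in V$ satisfies $\frac1m\sum_j\langle g_j,w\rangle^2\ge\|w\|^2/8$.

We use two standard facts [10, Chapters 4 and 8]. First, consider sets $\{z:p(\omega,z)>0\}$ indexed by $\omega\in\mathbb R^P$, where $p(\cdot,z)$ is a polynomial of degree at most $\Delta$. This family has VC dimension $O(P\log2\Delta)$. Second, for a family of VC dimension $v$, any $m\ge C(v+1)$ independent samples estimate all its probabilities within $0.01$, with probability at least $0.99$.

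Draw the $u^{(j)}$ and standard Gaussian vectors $g_j$ independently.

For (a), we may enlarge $V$ to have a basis of exactly $2t$ product vectors. Let these be the columns of $T$. Then $\|P_Vu\|>\tau$ is equivalent to
$$u^*T\operatorname{adj}(T^*T)T^*u-\tau^2\det(T^*T)>0.$$
This polynomial has $8tq$ real parameters and degree at most $4tq$, so the VC dimension is $O(tq^2)$. By (7), each of these sets has probability at most $2t(8/9)^{q/2}/\tau$, which is at most $0.01$ when $c$ is small.

For (b), use the sets $\{g:|\langle g,w\rangle|^2>\|w\|^2/4\}$, where $w$ is a sum of $2t$ product vectors. They also have VC dimension $O(tq^2)$. For real $w\ne0$, each has probability greater than $0.6$.

The bound on $\sum\|g_j\|^2$ holds with probability at least $1/2$. This proves the claim for large $C_1$.

Let $s_j$ be obtained from $u^{(j)}$ as $s$ was from $u$, and put
$$E=m^{-1/2}[s_1\ \cdots\ s_m\ \ g_1\ \cdots\ g_m],\qquad\|E\|_F^2\le3N.$$
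Take $J$ uniform in $[m]$ and $\lambda=20C_0Dm^{3/2}$. In dimension $2m$, let
$$B_0=C_0\sqrt{2m}\,I+G,\qquad B_1=B_0+\lambda e_Je_J^T.$$
The inputs are $A_i=EB_iE^T$. With probability at least $0.99$, both are PSD and
$$\operatorname{tr}A_0\le9C_0\sqrt m\,N,\qquad\operatorname{tr}A_1\ge\frac{\lambda N}{2m}=10C_0D\sqrt m\,N.$$
So a factor-$D$ estimate distinguishes them.

The answers are determined by $B_i$ on $Y=E^T(V\cap\mathbb R^N)$. By (b),
$$
\|P_Ye_J\|=\sup_{0\ne w\in V\cap\mathbb R^N}\frac{|\langle s_J,w\rangle|}{\sqrt m\,\|E^Tw\|}\le\sqrt{8/m}\,\|P_Vu^{(J)}\|.
$$
By (10), the projected signal has norm at most $\|P_Vu^{(J)}\|/(20\tau)$. On input $A_0$, the space $V$ is independent of $J$. Thus (a) verifies the hypothesis of Lemma 7, a contradiction. ∎

## 5. The optimal algorithm

Let $\mu$ be the law of $(u_1,\dots,u_q)$. In this section, unmarked expectations are with respect to $\mu$. Let $f(u)=u^*Bu$, where $B\succeq0$ and $\operatorname{tr}B=\mathbb Ef\le1$. Define
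$$d\nu=\frac{1+f}{1+\mathbb Ef}\,d\mu.$$

**The chain.** Start from $\mu$. At each step, stay put with probability $1/2$. Otherwise form $u'$ by resampling one uniformly chosen factor of $u$, and move to $u'$ with probability
$$\min\Big\{1,\frac{1+f(u')}{1+f(u)}\Big\}.$$
Each step costs at most one query, and the chain is reversible for $\nu$.

**Proposition 8.** For $0<\delta\le1/2$, after $(q/\delta)^C\beta^q$ steps the chain is within total variation distance $\delta$ of $\nu$.

The proof localizes Herbst's entropy argument [11] and derives a weak Poincaré inequality in the sense of [12]. Write
$$\operatorname{Ent}(F)=\mathbb E[F\log F]-\mathbb EF\log\mathbb EF,\qquad\xi(\alpha)=\operatorname{Ent}(X^\alpha)/\kappa(\alpha),$$
and
$$\mathcal D(g)=\mathbb E\big[\min\{1+f(u),1+f(u')\}\,(g(u)-g(u'))^2\big].$$

**Lemma 9 (one factor).** Let $f_0$ be a PSD quadratic form in $u_1$, and let $\psi$ be a function of $u_1$ with values in $[0,1]$. Let $0<\alpha\le1$ and $K\ge1$. With primes denoting evaluation at an independent copy of $u_1$, set
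$$
z=\mathbb Ef_0^\alpha,\qquad m_0=\mathbb E[f_0^\alpha\psi^2],\qquad d=\mathbb E\big[\min(f_0,f_0')^\alpha(\psi-\psi')^2\big].
$$
Then
$$
\operatorname{Ent}(f_0^\alpha\psi^2)\le\xi(\alpha)m_0+CK\sqrt{m_0(Kd+e^{-K}z)}+CKe^{-K}z.
$$

*Proof.* Assume $m_0>0$ and put $w=f_0^\alpha/z$. If $f_0(v)=v^*Qv$, then
$$f_0(v)^\alpha=\mathbb E_g|\langle Q^{1/2}g,v\rangle|^{2\alpha}/\Gamma(1+\alpha).$$
So $w$ is an average of variables each distributed as $X^\alpha/\kappa(\alpha)$. Convexity and (1) give
$$\mathbb E[w\log w]\le\xi(\alpha),\qquad\mathbb Ee^{w/4}\le\mathbb Ee^{(1+X)/2}\le4.$$
Consequently,
$$\mathbb E[w;\,w>8K]\le Ce^{-K},\qquad\mathbb E\big[w|\log w|;\,|\log w|>K\big]\le CKe^{-K}.$$

Let $\mathbb E_w$ denote expectation with density $w$. Put $a=\mathbb E_w\psi^2=m_0/z$ and $\Delta=\mathbb E_w|\psi^2-a|$. Unless $w$ or $w'$ exceeds $8K$, we have $ww'\le8K\min(w,w')$. By Cauchy–Schwarz,
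$$
\Delta\le\mathbb E\big[ww'|\psi^2-\psi'^2|\big]\le2\sqrt{a\,\mathbb E[ww'(\psi-\psi')^2]}\le C\sqrt{a(Kd/z+e^{-K})}.
$$

Now decompose
$$
\operatorname{Ent}(w\psi^2)=a\,\mathbb E_w\log w+\mathbb E_w[(\psi^2-a)\log w]+\mathbb E_w[\psi^2\log(\psi^2/a)].
$$
The first term is at most $a\xi(\alpha)$, and the second is at most $K\Delta+CKe^{-K}$.

If $a\le e^{-K}$, the third term is at most $a\log(1/a)\le Ke^{-K}$. Otherwise it is at most $(1+K)\Delta$, because
$$x\log(x/a)\le(x-a)_+(1+\log(1/a))\qquad(0\le x\le1).$$
Multiplying by $z$ completes the proof. ∎

**Lemma 10 (bottlenecks).** Let $0<\eta\le1/2$ and $K=K_0(q+\log(1/\eta))$, where $K_0\ge4$ is a large absolute constant. Suppose $\chi$ takes values in $[0,1]$ and
$$\mu(\chi>0)\le\tfrac12,\qquad\mathbb E[f;\chi=1]\ge\eta.$$
Then $\mathcal D(\chi)\ge c\,\eta K^{-11}\beta^{-q}$.

*Proof.* Put
$$F=f\chi^{2K},\qquad m(\alpha)=\mathbb EF^\alpha,\qquad\varphi(\alpha)=\frac1\alpha\log\frac{m(\alpha)}{\kappa(\alpha)^q}.$$
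We have $\varphi(1)\ge\log\eta$. Hölder's inequality gives $m(1/K)\le2^{-(1-1/K)}$, so by (1),
$$\varphi(1/K)\le-(K-1)\log2+q<\log\eta-1.$$

Apply the mean value theorem between $1$ and the last point before $1$ at which $\varphi=\log\eta-1$. This gives $\alpha\in(1/K,1)$ with $\varphi'(\alpha)\ge1$ and $\varphi(\alpha)\ge\log\eta-1$. Writing $m=m(\alpha)$, we obtain
$$
m\ge\eta\beta^{-q}/e\ge e^{-K/4-1}\tag{11}
$$
and, by differentiating $\varphi$,
$$
\operatorname{Ent}(F^\alpha)-q\xi(\alpha)m=\alpha^2\varphi'(\alpha)m\ge K^{-2}m.\tag{12}
$$

Entropy is subadditive under product measures [11]: $\operatorname{Ent}(F^\alpha)\le\sum_i\mathbb E\operatorname{Ent}_i(F^\alpha)$, where $\operatorname{Ent}_i$ integrates only over $u_i$. Apply Lemma 9 to each term, with $\psi=\chi^{K\alpha}$.

Since $1\le K\alpha\le K$, we have $|\psi-\psi'|\le K|\chi-\chi'|$. Also $f^\alpha\le1+f$ and $\mathbb Ef^\alpha\le1$. Cauchy–Schwarz therefore yields
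$$
\operatorname{Ent}(F^\alpha)-q\xi(\alpha)m\le CKq\Big(\sqrt{m\,(K^3\mathcal D(\chi)+e^{-K})}+e^{-K}\Big).
$$
Combine this with (11), (12) and $q\le K$:
$$K^{-4}\le C\sqrt{K^3\mathcal D(\chi)/m}+Ce^{-3K/8}.$$
For large $K_0$ the last term is at most $K^{-4}/2$. Hence $\mathcal D(\chi)\ge cK^{-11}m$, and (11) finishes the proof. ∎

*Proof of Proposition 8.* Let $g$ take values in $[0,1]$, and let $b$ be a median of $g$ under $\mu$. The Efron–Stein inequality gives
$$\mathbb E(g-b)^2\le2\operatorname{Var}_\mu g\le q\,\mathcal D(g).$$

Put $\chi_\pm=\min\{1,(g-b)_\pm/\eta\}$. Then $\mu(\chi_\pm>0)\le1/2$ and $\mathcal D(\chi_\pm)\le\mathcal D(g)/\eta^2$. If $\mathbb E[f;\chi_\pm=1]<\eta$ for both signs, then $\mathbb E[f(g-b)^2]\le3\eta$. Otherwise Lemma 10 gives $\mathcal D(g)\ge c\eta^3K^{-11}\beta^{-q}$, while $\mathbb E[f(g-b)^2]\le1$. In both cases,
$$
\operatorname{Var}_\nu g\le\mathbb E[(1+f)(g-b)^2]\le3\eta+C\eta^{-3}K^{11}\beta^q\,\mathcal D(g).\tag{13}
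$$

The transition operator $P$ is self-adjoint on $L^2(\nu)$ with spectrum in $[0,1]$, and $\langle g,(I-P)g\rangle_\nu\ge\mathcal D(g)/8$. Thus
$$\mathcal D(P^Tg)\le8\max_{0\le x\le1}(1-x)x^{2T}\le4/T.$$
Applying (13) to $P^Tg$ gives $\operatorname{Var}_\nu(P^Tg)\le4\eta$ once $T\ge C\eta^{-4}K^{11}\beta^q$. Since $\mu\le2\nu$,
$$|\mathbb E_\mu P^Tg-\mathbb E_\nu g|\le\sqrt{8\eta}.$$
Take $\eta=\delta^2/8$. ∎

### The upper bounds in Theorem 1

In problems 1 and 3, a query at $u$ gives $y(u)=W^*u$, where $W=w$ or $W=[A\ b]$. In problem 2, put $y(u)=\sqrt{u^*Au}$. The matrix $\Sigma=\mathbb E\,yy^*$ equals $W^*W$ or $\operatorname{tr}A$, respectively. It suffices to approximate $\Sigma$ within $1\pm O(\varepsilon)$ in the PSD order. For least squares, one then minimizes the approximate quadratic form.

Almost surely, $k$ independent samples of $y$ span the range of $\Sigma$. Restricting to that range, we may assume that $\Sigma$ is invertible.

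**Initialization.** Draw fresh independent samples $y_1,\dots,y_k$. For a fixed unit vector $z$, (1) and (3) give
$$\mathbb P\big(|z^*\Sigma^{-1/2}y|\le\tau\big)\le2^q\tau.$$
So with probability at least $0.99$, each $\Sigma^{-1/2}y_j$ is at distance at least $\tau=2^{-q}/(100k)$ from the span of the others. The matrix with these columns then has least singular value at least $\tau/\sqrt k$. With probability at least $0.99$, its squared Frobenius norm is at most $100k^2$. Hence $\Lambda=k\tau^{-2}\sum_jy_jy_j^*$ satisfies
$$\Sigma\preceq\Lambda\preceq10^6k^54^q\,\Sigma.$$

**Refinement.** Given $\Lambda\succeq\Sigma$, put $v=\Lambda^{-1/2}y$ and $f=\|v\|^2/k$. This is a PSD form in $u$ with $\mathbb Ef\le1$. For the corresponding measure $\nu$,
$$
\Lambda^{-1/2}\Sigma\Lambda^{-1/2}=\frac{\mathbb E_\nu[vv^*/(1+f)]}{\mathbb E_\nu[1/(1+f)]}.
$$
The integrands are bounded in norm by $k$ and $1$, and the denominator is at least $1/2$. Estimate both expectations by independent runs of the chain. By Proposition 8 and Hoeffding's inequality, $(kq/\varepsilon\delta)^C\beta^q$ queries give, with probability $1-\delta$, an estimate satisfying
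$$-\varepsilon\Lambda\preceq\widehat\Sigma-\Sigma\preceq\varepsilon\Lambda.$$

Set $\Lambda_{\rm new}=\widehat\Sigma+\varepsilon\Lambda$. Then $\Sigma\preceq\Lambda_{\rm new}\preceq\Sigma+2\varepsilon\Lambda$. For $\varepsilon\le1/8$, after $O(q+\log k)$ rounds we have $\Lambda\preceq2\Sigma$. One more round gives relative error $2\varepsilon$. Take $\delta=c/(q+\log k)$ and rescale $\varepsilon$. ∎

## 6. Oblivious embeddings

*Proof of Theorem 3(1).* Let $G$ be a real standard Gaussian vector independent of $S$. With probability at least $2/3-0.01$, we have $\|SG\|^2\le200N$.

Given $S\neq0$, the ratio $\|SG\|^2/\|S\|_F^2$ is a convex combination of squared standard Gaussians. By Jensen's inequality its moment of order $-1/4$ is at most an absolute constant. The ratio therefore exceeds some $c>0$ with probability at least $0.99$. It follows that
$$\mathbb P(\|S\|_F^2\le CN)\ge0.64.$$

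Let $s$ be the vector of Section 4, drawn independently. Then $\mathbb P(\|Ss\|^2\ge N/4)\ge2/3$, so both events hold together with probability at least $0.3$.

We have $\|Ss\|\le\max(\|Su\|,\|S\bar u\|)$, and $\bar u$ has the same law as $u$. Apply Proposition 6 with $\alpha=1-r$, followed by Markov's inequality and (2):
$$0.3\le Ct^r\kappa(1-r)^q\le C(t/\theta^q)^re^{r^2q}.$$
Taking $r=1/(2\sqrt q)$ gives $t\ge\theta^qe^{-C\sqrt q}$. ∎

*Proof of Theorem 3(2).* We use the truncation argument of [5] with the sharp moments (3). Let the columns of $U$ be an orthonormal basis of the subspace. Put
$$y=U^*u,\quad Y=\|y\|^2/k,\quad R=t/t_0,\quad L=\log(2t_0/\delta),\quad r=\sqrt{L/q}.$$
By (2) and the hypothesis on $t$,
$$\kappa(1+r)^qR^{-r}\le e^{-L}=\frac{\delta}{2t_0}.$$

By (3), the probability that any of the $t$ samples has $Y>R$ is at most $t\kappa(1+r)^qR^{-1-r}\le\delta/2$. For a unit vector $z$, Hölder's inequality and (3) bound the bias caused by truncation:
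$$\mathbb E[|z^*y|^2;\,Y>R]\le R^{-r}\,\mathbb E[|z^*y|^2Y^r]\le R^{-r}\kappa(1+r)^q\le\varepsilon/2.$$

The truncated summands $t^{-1}y_jy_j^*\mathbf 1_{\{Y_j\le R\}}$ are independent and PSD, with norm at most $k/t_0$. Their sum has mean between $(1-\varepsilon/2)I$ and $I$. By the matrix Chernoff inequality [13], its spectrum lies in $[1-\varepsilon,1+\varepsilon]$ except with probability $2k\exp(-c\varepsilon^2t_0/k)\le\delta/2$. ∎

## 7. What remains open

We have not optimized the polynomial factors in Theorem 1. Theorem 2 rules out subexponential algorithms but does not identify the optimal bases for full matrix–vector queries. For nonadaptive norm estimation with a nonlinear decoder, our results place the optimal base between $\beta_n$ and $\theta_n$. All the lower bounds concern general inputs, and inputs with additional structure may be easier.
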